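# Elliptic gamma units and Stark's conjecture for complex cubic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Bergeron, Charollois and García: smoothed values of the elliptic gamma function at complex cubic points are units in the predicted ray class fields and satisfy the predicted reciprocity law. We deduce the integral rank one abelian Stark conjecture for every abelian extension of every complex cubic field. We also show that these values generate the maximal abelian extension, which answers Hilbert's twelfth problem for these fields.

## 1. Introduction

Let $K\subset\mathbb C$ be a non-real cubic field, with ring of integers $\mathcal O$ and real embedding $\alpha\mapsto\alpha_{\mathbb R}$. Call $\alpha$ *positive* if $\alpha_{\mathbb R}>0$. Let $K(\mathfrak f)\subset\mathbb C$ be the narrow ray class field modulo $\mathfrak f$, and let $\sigma_{\mathfrak c}$ denote the Artin symbol. The positive units congruent to $1$ modulo $\mathfrak f$ form an infinite cyclic group. Let $\varepsilon=\varepsilon_{\mathfrak f}$ be its generator with $\varepsilon_{\mathbb R}<1$. For an assertion $P$, the symbol $[P]$ is $1$ if $P$ holds and $0$ otherwise.

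We recall the construction of [BCG, §2]. The data are:

- an ideal $\mathfrak f$ with $K(\mathfrak f)$ totally complex, which forces $\mathfrak f\ne\mathcal O$;
- a lattice $L=\mathfrak f\mathfrak b^{-1}$, with $\mathfrak b$ integral and prime to $\mathfrak f$;
- an ideal $\mathfrak a$ of prime norm $N$, prime to $6\,\mathrm N\mathfrak f$;
- an *admissible* $h\in K$.

We use only two consequences of admissibility: $h\equiv1\pmod L$, and $\mathfrak a^{-1}L=L+\mathbb Z\gamma/N$, where $\mathbb Z\gamma=\mathbb Qh\cap L$. Let $a:L\to\mathbb Z$ be the primitive form vanishing on $h$ and $\varepsilon^{-1}h$, its sign being fixed by an orientation convention. Put $b=a\circ\varepsilon^{-1}$ and

$$\kappa(u)=\frac{1-e^{2\pi iNu}}{(1-e^{2\pi iu})^N}.$$

This function is even, since $N$ is odd. The product defining the elliptic gamma function $\Gamma_{a,b}$ of [FHRZ] therefore turns the definition in [BCG] into

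$$\mathbf\Gamma_{\mathfrak a,h}(L)=\frac{\Gamma_{a,b}(h;\mathfrak a^{-1}L)}{\Gamma_{a,b}(h;L)^N}=\prod_{\delta\in L/\mathbb Z\gamma}\kappa\Big(\frac{h-\delta}{\gamma}\Big)^{[a(\delta)>0]-[b(\delta)>0]}.\tag{1.1}$$

This is a finite product of quotients $\Gamma(Nz,N\tau,N\sigma)/\Gamma(z,\tau,\sigma)^N$ of values of Ruijsenaars' elliptic gamma function, with $z,\tau,\sigma\in K$.

### New results

**Theorem A** (the conjecture of [BCG, §2.3]).

1. The number $\mathbf\Gamma_{\mathfrak a}(L)=\mathbf\Gamma_{\mathfrak a,h}(L)$ is independent of $h$ and is a unit of $K(\mathfrak f)$.
2. It has absolute value $1$ at every place above the real place of $K$.
3. For every integral ideal $\mathfrak c$ prime to $\mathfrak f$, we have $\sigma_{\mathfrak c}\,\mathbf\Gamma_{\mathfrak a}(L)=\mathbf\Gamma_{\mathfrak a}(\mathfrak c^{-1}L)$.

**Theorem B** (Stark's conjecture). Let $E\subset\mathbb C$ be a finite abelian extension of $K$ containing exactly $e$ roots of unity. Let $S$ be a finite set of at least three places of $K$, containing the archimedean and the ramified places. There is a unit $U$ of $E$ such that:

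1. $\zeta_S'(\sigma,0)=-\frac1e\log|\sigma U|^2$ for all $\sigma\in\mathrm{Gal}(E/K)$;
2. $|U|_w=1$ at every place $w$ not above the complex place of $K$;
3. $E(U^{1/e})/K$ is abelian.

If $|S|=2$, or if a different split place is distinguished, then $S$ contains two split places and the conjecture is known [T, IV.3.1]. So the rank one abelian Stark conjecture holds in full over $K$.

**Theorem C** (Hilbert's twelfth problem for $K$). The numbers (1.1) generate the maximal abelian extension of $K$.

### Previously known results

Stark [S] proved his conjecture over $\mathbb Q$ and over imaginary quadratic fields. Bergeron, Charollois and García gave numerical evidence for Theorem A and proved the limit formula [BCG, Theorem 3.2]: for data as above,

$$\log|\mathbf\Gamma_{\mathfrak a,h}(\mathfrak f\mathfrak b^{-1})|^2=\zeta_{\mathfrak f}'(\mathfrak{ab},0)-\mathrm N\mathfrak a\;\zeta_{\mathfrak f}'(\mathfrak b,0).\tag{1.2}$$

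Gray [G] proved independence of $h$ when $N$ is prime to the discriminant of $\varepsilon$. Zhang [Z], using work of Morain [M], proved it in general. Zhang also proved Stark's conjecture for $E\subset K\mathbb Q^{\rm ab}$, when $S$ contains all places above the primes ramified in $E/\mathbb Q$. Algebraicity of (1.1), the reciprocity law, and Stark's conjecture for general $E$ remained open.

Over real quadratic fields, Radchenko and Wheeler [RW] proved that the Stark–Shintani invariants are algebraic. They used finite analogues of the integral identities for Faddeev's quantum dilogarithm. According to [Z, §1], the analogues of assertions 1 and 2 of Theorem B have since been proved in that setting. I have not seen that later work, and its arithmetic part may overlap with §§5–6.

### Method

From [RW] I take the strategy of proving finite polynomial identities and analysing them with valuations and an uncertainty principle.

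The identity used here (Theorem 4.1) is a fixed point formula in the spirit of Atiyah and Bott, for a unit acting on the three-torus $(K\otimes\mathbb R)/L$. It was suggested by the Spiridonov–Warnaar inversion formula for Spiridonov's elliptic beta integral. The objects of §2 are an elementary substitute for the mini-holomorphic line bundles with Dirac singularities in the work of Kontsevich–Soibelman and Mochizuki on triply periodic monopoles.

The identity forces certain functions to be polynomials of degree at most $(p-1)/2$ modulo $p$. A maximum principle then yields a Frobenius congruence, valid for *every* extension of the $\mathfrak p$-adic valuation to $\mathbb C$. This gives algebraicity and reciprocity together.

The proof of Theorem A uses only classical function theory and algebraic number theory, including class field theory. Formula (1.2) is used only for Theorems B and C.

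## 2. Multipliers

Put $V=K\otimes\mathbb R=\mathbb C\times\mathbb R$ and $\mathbf e=(0,1)$. Let $z:V\to\mathbb C$ be the projection, and call its fibres *leaves*. We regard $K$ as a subset of both $V$ and $\mathbb C$. A *lattice* is a nonzero fractional ideal.

Throughout, $\eta$ is a unit with $0<\eta_{\mathbb R}<1$, and

$$G=G(L)=\{x\in K/L:\eta x=x\}\cong\mathcal O/(\eta-1).$$

A *height* on $L$ is a surjection $a:L\to\mathbb Z$ whose linear extension to $V$ satisfies $a(\mathbf e)>0$. Every primitive form is a height up to sign, because the form $\mathrm{Tr}(\xi\,\cdot)$ takes the value $\xi_{\mathbb R}$ at $\mathbf e$.

Given a height, put $H=L\cap\ker a$ and choose $\omega\in L$ with $a(\omega)=1$. Then $\mathbb C/H$ is an elliptic curve, on which $\omega$ has infinite order.

A *divisor* is a finitely supported function $D:K/L\to\mathbb Z$, also written $\sum D(u)[u]$. We view it as a function on $V$ that vanishes off $K$. It is *principal* if $\sum D(u)=0$ and $\sum D(u)u=0$.

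Let $\mathscr M$ be the field of meromorphic functions on $\mathbb C$. Let $\mathscr A$ be the ring of **all** maps $V\to\mathscr M$, $x\mapsto\varphi_x$. It contains $\mathscr M$ as the constant maps. An affine map $g(x)=\alpha x+\beta$ with $\alpha\in K^\times$ and $\beta\in K$ acts on both $V$ and $\mathbb C$. Put

$$(g^*\varphi)_x=\varphi_{gx}\circ g,\qquad \operatorname{ord}\varphi(x)=\operatorname{ord}_{z(x)}\varphi_x\quad(\varphi\in\mathscr A^\times).$$

If $\operatorname{ord}\varphi=0$, write $\varphi(x)=\varphi_x(z(x))\in\mathbb C^\times$. Translation by $\ell$ is denoted $\tau_\ell$.

**Definition.** A *frame* with divisor $D$ is an element $\varphi\in\mathscr A^\times$ such that:

- (F1) $\tau_\ell^*\varphi\in\mathscr M^\times\varphi$ for all $\ell\in L$;
- (F2) $\operatorname{ord}\varphi(x+t\mathbf e)-\operatorname{ord}\varphi(x)=\sum_{0<t'\le t}D(x+t'\mathbf e)$ for all $x\in V$ and $t>0$;
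- (F3) each compact set meets the support of $\operatorname{ord}\varphi$ in only finitely many leaves.

Let $D$ be $\eta$-invariant. An *$\eta$-multiplier with divisor $D$* is a function $\psi:K/L\to\mathbb C^\times$ of the form $\psi(x)=\Psi(x)$, where $\Psi\in\mathscr A^\times$ is $L$-invariant, $\operatorname{ord}\Psi=0$, and

$$\Psi\cdot\eta^*\varphi\in\mathscr M^\times\varphi$$

for some frame $\varphi$ with divisor $D$.

**Lemma 2.1.** Nonzero constants are multipliers with divisor $0$. Products and quotients of multipliers are multipliers, and their divisors add and subtract. If $\psi$ is an $\eta$-multiplier with divisor $D$, then:

(a) The function $\psi^{(n)}=\prod_{i=0}^{n-1}\psi\circ\eta^i$ is an $\eta^n$-multiplier with divisor $D$.

(b) Let $g:K/L'\to K/L$ be $x\mapsto\alpha x+\beta$, with $\alpha$ positive, $\alpha L'\subset L$ and $\beta\in G$. Then $\psi\circ g$ is a multiplier with divisor $D\circ g$.

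(c) Let $L\subset L'$, with projection $\pi:K/L\to K/L'$. Then $\pi_*\psi(x')=\prod_{\pi x=x'}\psi(x)$ is a multiplier with divisor $\pi_*D$.

(d) Let $s\in G$ and $\iota(x)=s-x$. Then $(\eta^D\psi)\circ\iota$ is a multiplier with divisor $-D\circ\iota$.

*Proof.* The first assertions and (a) follow at once from the definition. For (b), use $g^*\varphi$ and $g^*\Psi$, noting that $g$ commutes with $\eta$ up to translation by an element of $L$. For (c), use the products of $\tau_\delta^*\varphi$ and of $\tau_\delta^*\Psi$ over representatives $\delta$ of $L'/L$.

For (d), put $\zeta_x(z)=(z-z(x))^{-D(x)}$. Then $\zeta$ is $L$-invariant and $\eta^*\zeta=\eta^{-D}\zeta$. Along each leaf, $\operatorname{ord}(\zeta\varphi)$ is the left-continuous version of $\operatorname{ord}\varphi$. Hence $\iota^*(\zeta\varphi)$ is a frame with divisor $-D\circ\iota$. Use it with $\iota^*(\eta^D\Psi)$. ∎

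**Lemma 2.2.**

(a) Every $\eta$-invariant principal divisor is the divisor of an $\eta$-multiplier.

(b) If $\psi$ is an $\eta$-multiplier with divisor $0$, there are $c\in\mathbb C^\times$ and a character $\chi$ of $G$ such that

$$\prod_{y\in O}\psi(y)=c^{|O|}\chi\Big(\sum_{y\in O}y\Big)$$

for every finite $\eta$-stable set $O\subset K/L$. In particular $\psi|_G=c\chi$.

*Proof.* Fix a height. We first show that a frame $\varphi$ with divisor $0$ can be multiplied by an element of $\mathscr M^\times$ so that

$$\operatorname{ord}\varphi=0,\qquad\tau_\ell^*\varphi=\rho(\ell)\varphi\quad\text{for a homomorphism }\rho:L\to\mathbb C^\times.\tag{2.1}$$

The first condition is achieved by Weierstrass' theorem, using (F2) and (F3). The functions $R_\ell=\tau_\ell^*\varphi/\varphi$ then form a cocycle of nowhere vanishing entire functions. Its restriction to $H$ defines a line bundle on $\mathbb C/H$, and $R_\omega$ identifies this bundle with its translate by $\omega$. As $\omega$ has infinite order, the bundle has degree $0$. We may therefore make $R_\ell$ constant for $\ell\in H$. Then $R_\omega$ is $H$-periodic, hence constant too. This proves (2.1).

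(a) Write $D=\sum n_i[u_i]$ with $n_i=\pm1$, and choose lifts $u_i\in K$ with $\sum n_iu_i=0$. Let $R$ be an elliptic function on $\mathbb C/H$ with divisor $\sum n_i[u_i]$. Define a cocycle by $R_\omega=R$ and $R_\ell=1$ for $\ell\in H$. Put

$$n(x)=\sum_in_i\sum_{\substack{\delta\in L\\u_i+\delta=z(x)}}\big([a(x-u_i-\delta)\ge0]-[a(-\delta)\ge0]\big).$$

This function has the properties required of $\operatorname{ord}\varphi$ in (F2) and (F3), and $n(x+\ell)-n(x)=\operatorname{ord}_{z(x)}R_\ell$. For $x$ in a set of representatives of $V/L$, choose any $\varphi_x$ of order $n(x)$ at $z(x)$. Extend by $\tau_\ell^*\varphi=R_\ell\varphi$. This gives a frame with divisor $D$.

The frame $\varphi/\eta^*\varphi$ has divisor $0$, so some $\mathscr M^\times$-multiple of it satisfies (2.1), with a character $\rho$. Since $\mathbb C^\times$ is divisible, there is a character $\rho_1$ of $L$ with $\rho_1\circ(\eta-1)=\rho$. Multiply $\varphi$ by any function $\varphi_1:V\to\mathbb C^\times$ satisfying $\varphi_1(x+\ell)=\rho_1(\ell)\varphi_1(x)$. Then $\rho$ becomes trivial, and the multiple of $\varphi/\eta^*\varphi$ is the required $\Psi$.

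(b) Assume (2.1), and write $\Psi\eta^*\varphi=f\varphi$. Then $f$ is entire and nowhere zero, and $f(z+\ell)=\rho((\eta-1)\ell)f(z)$. So $f'/f$ is constant and $f=ce^{\beta z}$. After multiplying $\varphi$ by $e^{\beta z/(1-\eta)}$, we have $f=c$ and $\rho\circ\eta=\rho$. Thus $\psi(x)=c\,\varphi(x)/\varphi(\eta x)$. The formula follows with $\chi(x)=\rho((1-\eta)x)$. ∎

## 3. The elliptic gamma multiplier

Following Kato's characterization of theta functions [K, §1], call a multiplier *normalized* if

$$\prod_{my=x}\psi(y)=\psi(x)\qquad(x\in K/L,\ m=2,3).$$

This property is preserved by products, quotients, $\psi\mapsto\psi^{(n)}$, and push-forward. It is also preserved by pull-back along the maps of Lemma 2.1(b) that have $\beta=0$ and degree prime to $6$.

**Lemma 3.1.** Two normalized $\eta$-multipliers with the same divisor agree on $G$.

*Proof.* Apply Lemma 2.2(b) to their quotient, with $O=\{y:my=x\}$ and $x\in G$. This gives $c^{m^3}\chi(m^2x)=c\chi(x)$. Hence $c^7=c^{26}=1$ and $\chi^3=\chi^8=1$, so $c=1$ and $\chi=1$. ∎

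Let $\mathfrak a\nmid6$ have prime norm $N$, and put $D_{\mathfrak a}=\mathbf 1_{\mathfrak a^{-1}L}-N\mathbf 1_L$. Choose a primitive $\gamma\in L$ with $\mathfrak a^{-1}L=L+\mathbb Z\gamma/N$. Let $a$ be the height vanishing on $\gamma$ and $\eta^{-1}\gamma$. Then $b=a\circ\eta^{-1}$ is also a height vanishing on $\gamma$. Put $n(w)=[b(w)\ge0]-[a(w)\ge0]$.

**Proposition 3.2.** The function

$$\psi(x)=\prod_{w\in(x+L)/\mathbb Z\gamma}\kappa(w/\gamma)^{n(w)},\tag{3.1}$$

where factors with exponent $0$ are omitted, is a normalized $\eta$-multiplier with divisor $D_{\mathfrak a}$. For $x\in G$ outside $\mathfrak a^{-1}L/L$, it satisfies $\psi(x)\psi(-x)=1$.

*Proof.* The function $\kappa$ is even and $1$-periodic, and it tends to $1$ exponentially as $|\mathrm{Im}\,u|\to\infty$. For $m=2,3$,

$$\prod_{j\bmod m}\kappa(u+j/m)=\kappa(mu).\tag{3.2}$$

Define

$$\Psi_x(z)=\prod_{\delta\in L/\mathbb Z\gamma}\kappa\Big(\frac{z-\delta}\gamma\Big)^{n(x-\delta)}.$$

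The forms $a,b$ are coordinates on $V/\mathbb R\gamma$. On this plane, the linear form $\mathrm{Im}(z/\gamma)$ vanishes only on $\mathbb R\mathbf e$. So on the region $ab\le0$, its absolute value is bounded below by a positive multiple of $|a|+|b|$. Hence the product converges.

Clearly $\Psi$ is $L$-invariant. If $\kappa((z-\delta)/\gamma)$ has a zero or pole at $z(x)$, then $x-\delta\in\mathbb R\mathbf e+\mathbb Q\gamma$, and so $n(x-\delta)=0$. Thus $\operatorname{ord}\Psi=0$.

For $c\in\{a,b\}$, let $H_c=L\cap\ker c$, and put

$$\theta_c(z)=\prod_{\delta\in H_c/\mathbb Z\gamma}\kappa\Big(\frac{z-\delta}\gamma\Big),\qquad\varphi^c_x(z)=\prod_{\delta\in L/H_c}\theta_c(z-\delta)^{[c(x-\delta)\ge0]-[c(-\delta)\ge0]}.$$

The function $\theta_c$ is elliptic for $H_c$, and its divisor is the restriction of $D_{\mathfrak a}$ to $\ker c$. The second product is finite. It follows that $\varphi^c$ is a frame with divisor $D_{\mathfrak a}$.

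The $H_a$-elliptic functions $\theta_b(\eta z)$ and $\theta_a(z)$ have the same divisor. By (3.2), both are invariant under the norms for multiplication by $2$ and by $3$. Their constant ratio $r$ therefore satisfies $r^4=r^9=r$, so $r=1$. Hence $\eta^*\varphi^b=\varphi^a$. Comparing exponents gives $\Psi\varphi^a=\Psi_0\varphi^b$, where $\Psi_0\in\mathscr M^\times$. So (3.1) is a multiplier with divisor $D_{\mathfrak a}$. It is normalized by (3.2).

Finally, $n(w)+n(-w)=[b(w)=0]-[a(w)=0]$. Thus $\psi(x)\psi(-x)=\beta_b(x)/\beta_a(x)$, where $\beta_c(x)=\theta_c(w)$ if $x$ has a lift $w\in\ker c$, and $\beta_c(x)=1$ otherwise. Since $\beta_b(\eta x)=\beta_a(x)$, the last assertion follows. ∎

Suppose $x\in K/L$ has annihilator $\mathfrak f\ne\mathcal O$, and $\mathfrak a\nmid6\mathfrak f$. Define

$$\mathbf u_{\mathfrak a}(x,L)=\psi(x),$$

where $\psi$ is any normalized $\varepsilon_{\mathfrak f}$-multiplier with divisor $D_{\mathfrak a}$. By Lemma 3.1 and Proposition 3.2 this is well defined, and

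$$\mathbf u_{\mathfrak a}(\alpha x,\alpha L)=\mathbf u_{\mathfrak a}(x,L)\quad(\alpha\text{ positive}),\qquad\mathbf u_{\mathfrak a}(-x,L)=\mathbf u_{\mathfrak a}(x,L)^{-1}.\tag{3.3}$$

Dividing by a positive lift of $x$ takes $(x,L)$ to a pair $(1,\mathfrak{fb}^{-1})$, with $\mathfrak b$ integral and prime to $\mathfrak f$. By (3.3), the value $\mathbf u_{\mathfrak a}(1,\mathfrak{fb}^{-1})$ depends only on the narrow ray class of $\mathfrak b$.

Now compare (1.1) with (3.1), using $a(h)=b(h)=0$. If the form $a$ in (1.1) is a height, the product is $\psi(h)$. If $-a$ is a height, the product is $\psi(-h)$. The convention of [BCG] prescribes the orientation of $z:\ker a\otimes\mathbb R\to\mathbb C$, which amounts to prescribing the sign of $a(\mathbf e)$. Therefore

$$\mathbf\Gamma_{\mathfrak a,h}(L)=\mathbf u_{\mathfrak a}(1,L)^{\pm1},\tag{3.4}$$

with a sign independent of $\mathfrak f,L,\mathfrak a$ and $h$. In particular the left side is independent of $h$.

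## 4. A convolution identity

A *four-term divisor* is a divisor

$$D=[u_1]+[u_2]-[u_3]-[u_4],\qquad u_1+u_2=u_3+u_4\ \text{ in }K/L.$$

The points need not be distinct.

**Theorem 4.1.** Let $\psi$ be an $\eta$-multiplier with a four-term divisor $D$. Let $s\in G$, and suppose $D(s-\cdot)\ne D$. There are Laurent polynomials $P_x,Q_y\in\mathbb Z[\frac12][T^{\pm1}]$ with $P_x(1)=Q_y(1)=1$ such that

$$\frac1{1-\eta}\sum_{x\in G}P_x(\eta)\,\psi(x)\psi(s-x)+\frac1{1+\eta}\sum_{\substack{y\in K/L\\y+\eta y=s}}Q_y(-\eta)\,\psi(y)\psi(\eta y)=0.\tag{4.1}$$

Informally, the line bundle behind $\psi(x)\psi(s-x)$ has no cohomology invariant under $x\mapsto s-x$. So the Lefschetz numbers of $x\mapsto\eta x$ and $x\mapsto s-\eta x$ add up to zero. The proof is a direct residue calculation.

### Step 0. Normalizations

Choose $o\in K$ with $2o\equiv s$, and pull back all the data by $\tau_o$. The reflection $x\mapsto s-x$ becomes $\iota_0(x)=-x$. Multiplication by $\eta$ becomes $g(x)=\eta x+(\eta-1)o$, which commutes with $\iota_0$ modulo $L$. We keep the names $\varphi,\Psi,\psi,D,u_i$. Thus $\Psi g^*\varphi\in\mathscr M^\times\varphi$.

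The hypothesis now says that $D$ is not even. This has two consequences in $K/L$:

- the points $(v_1,v_2,v_3,v_4)=(u_1,u_2,-u_3,-u_4)$ satisfy $v_i+v_j\neq0$ for $i\ne j$;
- at least one $u_i$ is not killed by $2$.

Fix a height $a$, with $H$ and $\omega$ as in §2. Use coordinates $(\lambda,t)=(z(x),a(x))$ on $V$. Choose lifts $u_i\in K$ such that

$$2u_i\in L\ \Longrightarrow\ \begin{cases}a(u_i)>0&(i=1,2),\\a(u_i)<\frac12&(i=3,4).\end{cases}\tag{4.2}$$

By adjusting the lift of a point not killed by $2$, arrange also that

$$a(u_1+u_2-u_3-u_4)=-1.\tag{4.3}$$

Let $W$ be the group of maps $x\mapsto\pm x+\ell$ with $\ell\in L$. Put $\iota_1(x)=\omega-x$, so that $\iota_j$ preserves the plane $t=j/2$ for $j=0,1$. Put $\mathcal C=Wg=gW$.

Consider the $\mathscr M$-lines

$$M=\mathscr M\varphi,\qquad F=\mathscr M\,\varphi\,\iota_0^*\varphi$$

in $\mathscr A$. The group $W$ acts on $F$ by pull-back. The element $\Theta=\Psi\,\iota_0^*\Psi$ is $W$-invariant. For $k\in\mathcal C$, the operator

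$$k^\#f=\Theta\,k^*f$$

preserves $F$, and $\operatorname{ord}(k^\#f)=(\operatorname{ord}f)\circ k$.

### Step 1. Moving the jumps

For $m\in M\setminus\{0\}$ and $t\notin\frac12\mathbb Z$, define

$$o_{(\lambda,t)}(m)=\operatorname{ord}m(\lambda,-\infty)+\sum_{\substack{i=1,2\\\lambda\in u_i+L}}[t>a(\lambda-u_i)]-\sum_{\substack{i=3,4\\\lambda\in u_i+L}}[t>a(\lambda-u_i)+\tfrac12].$$

This agrees with $\operatorname{ord}m$ near both ends of each leaf. It satisfies $o_x(\tau_\ell^*m)=o_{x+\ell}(m)$. For fixed $t$ it has discrete support in $\lambda$, by (F3). So it makes $M$ the space of meromorphic sections over $\mathbb C$ of the pull-back of a line bundle $\mathcal M_t$ on $\mathbb C/H$. By construction,

$$\mathcal M_{1/4}=\mathcal M_{-1/4}([u_1]+[u_2])=\mathcal M_{3/4}([u_3]+[u_4]).$$

On the other hand, $\tau_{-\omega}^*$ shows that a divisor for $\mathcal M_{3/4}$ is obtained by translating a divisor for $\mathcal M_{-1/4}$ by $\omega$. Abel's theorem and (4.3) give $(\deg\mathcal M_{-1/4})\,\omega\equiv-\omega\pmod H$. Hence $\mathcal M_{-1/4}$ and $\mathcal M_{3/4}$ have degree $-1$.

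Choose $H$-invariant elements $m_0,m_1\in M$ whose divisors, as sections of $\mathcal M_{-1/4}$ and $\mathcal M_{3/4}$ respectively, have the form $-[q_0]$ and $-[q_1]$.

On $F$, define

$$o_x(m\,\iota^*m')=o_x(m)+o_{\iota x}(m'),$$

where $\iota\in W$ is any reflection. This is independent of all choices, and $o_x(w^*f)=o_{wx}(f)$ for $w\in W$. Write $\operatorname{div}f$ for the divisor $\lambda\mapsto o_{(\lambda,1/4)}(f)$.

The element $f_j=m_j\,\iota_j^*m_j$ is invariant under $H$ and $\iota_j$. On $\mathbb C/H$,

$$\begin{aligned}\operatorname{div}f_0&=[u_1]+[u_2]-[q_0]-[\iota_0q_0],\\ \operatorname{div}f_1&=[u_3]+[u_4]-[q_1]-[\iota_1q_1].\end{aligned}\tag{4.4}$$

### Step 2. A Szegő kernel

The point $c=u_1+u_2$ is not in $H$. By (4.4), there is an $H$-invariant $f_*\in F$ with divisor $[c]-[0]$. Let $\vartheta$ be the Weierstrass sigma function of $H$, and put

$$S_{f_*}(z_1,z_2)=\frac{\vartheta(z_2-z_1+c)\,\vartheta(z_1)\,\vartheta(z_2-c)}{\vartheta(z_2-z_1)\,\vartheta(c)\,\vartheta(z_1-c)\,\vartheta(z_2)}.$$

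For $f=rf_*$ with $r\in\mathscr M^\times$, put $S_f=S_{f_*}\,r(z_2)/r(z_1)$. These kernels have the following properties:

- $S_f$ is elliptic in each variable if $f$ is $H$-invariant;
- $(z_2-z_1)S_f$ equals $1$ on the diagonal;
- the divisor of $S_f$ on $\mathbb C^2$ is at least $\mathrm{pr}_2^*\operatorname{div}f-\mathrm{pr}_1^*\operatorname{div}f-\{z_1-z_2\in H\}$.

For $k\in\mathcal C$, define a meromorphic differential on $\mathbb C$ by

$$\Omega_k=S_f(kz,z)\,\frac{k^\#f}{f}\,dz.$$

It does not depend on $f\in F\setminus\{0\}$. Taking $f=f_*$ shows that $\Omega_{\tau_\ell k\tau_{\ell'}}=\tau_{\ell'}^*\Omega_k$ for $\ell,\ell'\in H$.

**Claim 1.** For $j=0,1$, the form $\Omega_k+\iota_j^*\Omega_{k\iota_j}$ is unchanged when $k$ is replaced by $\iota_jk$.

Let $\xi_j$ be an elliptic function with polar divisor $[q_j]+[\iota_jq_j]$. It realizes the quotient of $\mathbb C/H$ by $\iota_j$ as $\mathbb P^1$. For general $z_1$, the form $S_{f_j}(z_1,z_2)\,dz_2$ has divisor at least $-[z_1]-[q_j]-[\iota_jq_j]$, and residue $1$ at $z_1$.

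Its trace to $\mathbb P^1$ therefore has at most simple poles at $\xi_j(z_1)$ and $\infty$, with residue $1$ at the former, and no other poles. This determines the trace:

$$S_{f_j}(z_1,z_2)-S_{f_j}(z_1,\iota_jz_2)=\frac{\xi_j'(z_2)}{\xi_j(z_2)-\xi_j(z_1)}.$$

Since $f_j$ and $\Theta$ are $\iota_j$-invariant, we obtain

$$\Omega_k+\iota_j^*\Omega_{k\iota_j}=\frac{k^\#f_j}{f_j}\cdot\frac{d\xi_j(z)}{\xi_j(z)-\xi_j(kz)}.$$

Both factors are unchanged under $k\mapsto\iota_jk$. This proves Claim 1.

### Step 3. Avoiding the unwanted poles

Let $o_\lambda^{\min}(f)$ be the smaller of the two numbers $\operatorname{ord}f(\lambda,\pm\infty)$. Then $o^{\min}_\lambda(k^\#f)=o^{\min}_{k\lambda}(f)$. The function

$$n(\lambda,t)=o_{(\lambda,t)}(f)-o^{\min}_\lambda(f)$$

is independent of $f\in F\setminus\{0\}$ and is $W$-invariant.

From now on fix $f\in F$ with $\operatorname{div}f=0$ on $\mathbb C$. It exists by Weierstrass' theorem. Then

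$$\operatorname{ord}_\lambda(k^\#f/f)=n(\lambda,\tfrac14)-n(k\lambda,\tfrac14).\tag{4.5}$$

Put $B(\lambda)=\#\{i:\lambda\in v_i+L\}$. The function $B$ is $g$-invariant, because the positive and negative parts of $D$ are. As $t$ increases, $n(\lambda,t)$ makes $B(\lambda)$ unit steps up and $B(-\lambda)$ unit steps down. It vanishes identically if both numbers are zero. The remaining leaves form finitely many $W$-orbits and are of two kinds.

* *Exactly one of $B(\pm\lambda)$ is nonzero.* Then $n(\lambda,\cdot)$ is monotone, and the leaf has trivial stabilizer in $W$.
* *Both are nonzero.* Then $2\lambda\in L$, and $\lambda\in u_i+L$ for exactly one index $i$. Consider the leaf $\lambda=u_i$. If $i\le2$, there is a step up at $0$ and a step down at $2a(u_i)$. If $i\ge3$, there is a step up at $2a(u_i)-\frac12$ and a step down at $\frac12$. By (4.2), $n(\lambda,\cdot)$ is the indicator function of a nonempty interval centred at $a(\lambda)$.

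In all cases $n\ge0$, and its maximum on the leaf is $\max(B(\lambda),B(-\lambda))$. This maximum is the same for $\lambda$ and $k\lambda$.

On each of these special leaves, let $X$ be the largest open interval on which $n$, where defined, is maximal. Let $Y$ be the closure in the leaf of $\{n>0\}$. Taking unions over the special leaves gives $W$-stable sets $X$ and $Y$. On a given special leaf, $X$ and $g^{-1}Y$ are either half-lines pointing the same way, or concentric bounded intervals.

Hence there is a $W$-equivariant map $\mu:V\to V$, of bounded displacement, which is an increasing homeomorphism of each leaf and satisfies

$$g^{-1}Y\subset\mu(X).$$

To construct it, choose one leaf in each special $W$-orbit. On a leaf of the first kind, use a translation. On a leaf of the second kind, use a symmetric stretching that is the identity outside a compact set. Extend by equivariance, and use the identity on all other leaves. No continuity across leaves is needed.

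Define continuous functions $k_\lambda:\mathbb R\to\mathbb R$ by $k\mu(\lambda,t)=(k\lambda,k_\lambda(t))$.

**Claim 2.** If $k_\lambda$ has a fixed point in $[0,\frac12]$ and $k\lambda-\lambda\notin H$, then $\Omega_k$ is holomorphic at $\lambda$.

It suffices to show that (4.5) is nonnegative. This is clear if $n(k\lambda,\frac14)=0$. Otherwise, let $t$ be the fixed point. Then $k\mu(\lambda,t)=(k\lambda,t)\in Y$. Since $k^{-1}Y=g^{-1}Y$, we get $(\lambda,t)\in X$. Thus $n(\lambda,\frac14)$ is maximal, which proves Claim 2.

### Step 4. The residue theorem

Multiplication by $\eta$ preserves no rational plane. So $H\cap\eta^{-1}H=\mathbb Z\gamma$ for some $\gamma\ne0$, and $L/(H+\eta H)$ is finite. Hence $H\backslash\mathcal C/H$ is finite. Each $\Omega_k$ descends to the cylinder $Z=\mathbb C/\mathbb Z\gamma$.

Let $\Omega$ be a meromorphic differential on $Z$, and let $\epsilon:Z\to\mathbb R$ be constant near each end. Define

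$$\langle\epsilon,\Omega\rangle=\sum_{\lambda\in Z'}\epsilon(\lambda)\operatorname{Res}_\lambda\Omega-\frac1{2\pi i}\int_{\partial Z'}\epsilon\,\Omega,$$

where $Z'$ is a sufficiently large compact annulus with no pole on its boundary. By the residue theorem, this does not depend on $Z'$. The pairing is bilinear and invariant under translations and reflections of $Z$.

Put

$$\epsilon_{k,j}(\lambda)=\tfrac12\operatorname{sgn}\big(k_\lambda(j/2)-j/2\big),\qquad\operatorname{sgn}0=0.$$

This is a function on $Z$. The argument of the sign differs by a bounded amount from a nonzero real linear form in $\lambda$, which has kernel $\mathbb R\gamma$ and is independent of $j$. So $\epsilon_{k,j}$ is constant near each end, and $\epsilon_{k,0}-\epsilon_{k,1}$ has compact support.

Equivariance of $\mu$ gives, for $\ell,\ell'\in H$,

$$\epsilon_{\tau_\ell k\tau_{\ell'},j}=\epsilon_{k,j}\circ\tau_{\ell'},\qquad\epsilon_{k\iota_j,j}=\epsilon_{k,j}\circ\iota_j,\qquad\epsilon_{\iota_jk,j}=-\epsilon_{k,j}.$$

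Thus $\Lambda_j=\sum_{k\in H\backslash\mathcal C/H}\langle\epsilon_{k,j},\Omega_k\rangle$ is well defined. Reindexing by $k\mapsto k\iota_j$ gives

$$2\Lambda_j=\sum_k\langle\epsilon_{k,j},\ \Omega_k+\iota_j^*\Omega_{k\iota_j}\rangle.$$

By Claim 1, reindexing by $k\mapsto\iota_jk$ changes the sign of this sum. So $\Lambda_0=\Lambda_1=0$. In the difference $\Lambda_0-\Lambda_1$ the boundary integrals cancel, leaving the finite sum

$$\sum_{k\in H\backslash\mathcal C/H}\ \sum_{\lambda\in Z}(\epsilon_{k,0}-\epsilon_{k,1})(\lambda)\operatorname{Res}_\lambda\Omega_k=0.\tag{4.6}$$

### Step 5. The residues

By the intermediate value theorem and Claim 2, only pairs with $k\lambda\equiv\lambda\pmod H$ contribute to (4.6). Each such pair has a representative with $k\lambda=\lambda$, unique up to conjugation by $H$.

Let $x_k\in K$ be the fixed point of $k$, and let $k'=\pm\eta$ be its slope. We can compute $k^\#f/f\in\mathscr M$ from its component at $x_k\in V$. This gives

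$$\operatorname{Res}_{x_k}\Omega_k=\frac{\Theta(x_k)\,(k')^{\operatorname{ord}f(x_k)}}{1-k'},\qquad\Theta(x)=\psi(x)\psi(-x).$$

For an interval $J=[t_1,t_2]$ between consecutive points of $\frac12\mathbb Z$, put

$$i(k,J)=\tfrac12\operatorname{sgn}(k_{x_k}(t_1)-t_1)-\tfrac12\operatorname{sgn}(k_{x_k}(t_2)-t_2),$$

$$d(k,J)=\operatorname{ord}f(x_k)-o_{(x_k,t)}(f)\qquad(t_1<t<t_2),$$

$$C(k,J)=i(k,J)\,(k')^{d(k,J)}\,\frac{\Theta(x_k)}{1-k'}.$$

The integer $d(k,J)$ is unchanged if $f$ is replaced by any nonzero element of $F$. It follows that $C(wkw^{-1},wJ)=C(k,J)$ for $w\in W$. (A reflection reverses both signs in $i(k,J)$ and also exchanges the endpoints.)

Equation (4.6) says that the sum of $C(k,[0,\frac12])$ over the $H$-conjugacy classes of $k$ is zero. Conjugating by $\iota_0$ gives the same statement for $[-\frac12,0]$. Adding the two, the sum of $C(k,J)$ over all $L$-orbits of pairs $(k,J)$ is zero.

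The group $L$ acts freely on $\mathcal C$ by conjugation. Its orbits correspond to the fixed points on $K/L$ of $g$ and of $-g$. For each representative $k$, the sum over $J$ is

$$\frac{P_k(k')\,\Theta(x_k)}{1-k'},\qquad P_k(T)=\sum_Ji(k,J)\,T^{d(k,J)}.$$

We have $k_{x_k}(t)-t=(\pm\eta_{\mathbb R}-1)t+O(1)$, and the slope is negative. So the sum defining $P_k$ is finite, and $P_k(1)$ telescopes to $1$. Undoing the translation of Step 0 gives (4.1). ∎

## 5. $p$-adic rigidity

In this section we assume:

> $(*)$ $\ \mathfrak p$ is an unramified prime of $K$ of prime norm $p\ge11$. It divides $\eta-1$, and no other prime above $p$ does.

Let $v:\mathbb C^\times\to\mathbb R$ be **any** valuation extending the $\mathfrak p$-adic valuation of $K$, with $v(p)=1$. A bar denotes reduction to its residue field.

Put $r=v(\eta-1)$. For every lattice $L$, the Sylow $p$-subgroup of $G(L)$ is cyclic of order $p^r$. Its subgroup of order $p$ is $A=\mathfrak p^{-1}L/L$. We have $v(1+\eta)=0$. Also $|1-\eta|^2>\mathrm N(1-\eta)\ge11$, so $|1+\eta|>1$ and

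$$\mathrm N(1+\eta)>1.\tag{5.1}$$

Let $G_2=G_2(L)\supset G$ be the fixed group of $\eta^2$ on $K/L$.

A function from $G$ to the residue field has *half degree* if, on each coset of $A\cong\mathbb F_p$, it is given by a polynomial of degree at most $(p-1)/2$.

**Lemma 5.1.** Let $f:G\to\mathbb C$ satisfy $v(f(x))\ge0$ for all $x$, and $v\big(\sum_xf(x)f(s-x)\big)\ge r$ for all $s$. Then $\bar f$ has half degree.

*Proof.* The Fourier transform turns convolution into multiplication, so $v(\sum_x f(x)\chi(x))\ge r/2$ for every character $\chi$.

Put $P=p^r$. Let $t$ generate the Sylow $p$-subgroup, fix $x\in G$, and put

$$\Phi(T)=\sum_{j=0}^{P-1}f(x+jt)\,T^j.$$

The indicator function of $x+\langle t\rangle$ is a $v$-integral combination of characters. Hence $v(\Phi(\zeta^i))\ge r/2$ for all $i$, where $\zeta$ is a primitive $P$-th root of unity.

Put $(\zeta)_j=\prod_{i=1}^j(1-\zeta^i)$. We have $(\zeta)_{P-1}=P$, and $v(1-\zeta^i)=v(1-\zeta^{-i})>0$. Therefore $v((\zeta)_j)<r/2$ for $j<(P-1)/2$.

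Expand $\Phi=\sum_jc_j\prod_{0\le i<j}(T-\zeta^i)$. The coefficients $c_j$ are $v$-integral, and Newton's interpolation formula gives

$$c_j=\sum_{i=0}^j\frac{\Phi(\zeta^i)}{\prod_{0\le i'\le j,\ i'\ne i}(\zeta^i-\zeta^{i'})}.$$

The $i$-th denominator has the valuation of $(\zeta)_i(\zeta)_{j-i}$. This is at most $v((\zeta)_j)$, because Gaussian binomial coefficients are integral. So $\bar c_j=0$ for $j<(P-1)/2$, and $(T-1)^{(P-1)/2}$ divides $\bar\Phi$.

In particular $(T^{P/p}-1)^{(p-1)/2}$ divides $\bar\Phi$. Collecting the terms whose exponents are divisible by $P/p$, we find that $(T-1)^{(p-1)/2}$ divides $\sum_{j=0}^{p-1}\bar f(x+jt')\,T^j$, where $t'=(P/p)t$. Hence

$$\sum_{j\in\mathbb F_p}\bar f(x+jt')\,j^i=0\qquad\big(0\le i<(p-1)/2\big).$$

If $j\mapsto\bar f(x+jt')$ has degree $d\le p-1$, the sum with $i=p-1-d$ is nonzero. So $d\le(p-1)/2$. ∎

**Lemma 5.2.** Let $\psi$ be an $\eta$-multiplier with a four-term divisor $D$. Suppose $v(\psi^{(2)})\ge0$ on $G_2$. Then $v(\psi)\ge0$ on $G$, and $\bar\psi|_G$ has half degree.

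*Proof.* On $G$ we have $\psi^{(2)}=\psi^2$, which gives the first assertion. Let $s\in G$. We check the remaining hypothesis of Lemma 5.1.

If $D(s-\cdot)\ne D$, use (4.1). Every $y$ with $y+\eta y=s$ lies in $G_2$. So the first sum in (4.1) has valuation at least $r$. Since $v(P_x(\eta)-1)\ge r$, the factors $P_x(\eta)$ may be dropped.

If $D(s-\cdot)=D$, Lemmas 2.1(d) and 2.2(b) give $\eta^{D(x)}\psi(x)\psi(s-x)=c\chi(x)$ on $G$, with $v(c)\ge0$. The sum of this function is $0$ or $c|G|$, so it has valuation at least $r$. The powers of $\eta$ may again be dropped. ∎

**Proposition 5.3.** Every $\eta^2$-multiplier whose divisor is principal and supported on $G_2$ has constant valuation on $G_2$.

*Proof.* Let $D$ be a principal divisor supported on $G_2(L)$, and let $\xi$ be an $\eta^2$-multiplier with divisor $D$. By Lemma 2.2, $\xi$ exists, and $v(\xi)|_{G_2}$ is determined by $D$ up to an additive constant. Normalize this function to have mean zero.

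The result is additive in $D$ and commutes with translations by $G_2$. Principal divisors span the space of real functions of mean zero on $G_2$. So there is a unique function $\nu_L:G_2(L)\to\mathbb R$ of mean zero such that, for all $D$ and $\xi$,

$$v(\xi(y))=\sum_uD(u)\,\nu_L(y-u)+\text{const}\qquad(y\in G_2).\tag{5.2}$$

We must show that $\nu_L=0$.

By Lemma 2.1(b), $\nu_{\alpha L}(\alpha y)=\nu_L(y)$ for positive $\alpha$. In particular $\nu_L$ is $\eta$-invariant. Since the class number is finite, the functions $\nu_L$ together take only finitely many values.

Suppose $L\subset L'$ and $L'/L\subset G_2(L)$. Then

$$\nu_{L'}(y)=\sum_{t\in L'/L}\nu_L(y+t)+\text{const}\qquad(y\in G_2(L)).\tag{5.3}$$

Indeed, by Lemma 2.1(c), the difference between $\nu_{L'}(y)$ and the sum has constant convolution with every principal divisor. That constant is zero, as the convolution has mean zero. So the difference is constant.

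Now put

$$m=\max\{\nu_L(u')-\nu_L(u):\ L\text{ a lattice},\ u,u'\in G_2(L),\ (1+\eta)(u-u')=0\}.$$

Suppose that $m>0$, and choose $L,u,u'$ attaining the maximum. The divisor

$$[-u]+[-\eta u]-[-u']-[-\eta u']$$

is an $\eta$-invariant four-term divisor. Let $\psi$ be an $\eta$-multiplier with this divisor. By (5.2), there is a constant $c$ such that for all $y\in G_2$,

$$v(\psi^{(2)}(y))-2c=\big(\nu_L(y+u)-\nu_L(y+u')\big)+\big(\nu_L(y+\eta u)-\nu_L(y+\eta u')\big).$$

Both differences are of the kind occurring in the definition of $m$. So the right side lies in $[-2m,2m]$ **on all of $G_2$**. For $x\in G$, the $\eta$-invariance of $\nu_L$ gives

$$w(x):=v(\psi(x))-c=\nu_L(x+u)-\nu_L(x+u')\in[-m,m],\qquad w(0)=-m.$$

Lemma 5.2 therefore applies to $\psi/\psi(0)$. Its reduction on $A$ is a nonzero polynomial of degree at most $(p-1)/2$. Hence $w=-m$ at no fewer than $(p+1)/2$ points of $A$.

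If $w(t)=m$ for some $t\in A$, the same argument applied to $\psi(t)/\psi$ would give $(p+1)/2$ points of $A$ with $w=m$. This is impossible, as $|A|=p$. So $w<m$ on $A$, and

$$\sum_{t\in A}w(t)<-\frac{p+1}2m+\frac{p-1}2m=-m.$$

But by (5.3), this sum equals $\nu_{\mathfrak p^{-1}L}(u)-\nu_{\mathfrak p^{-1}L}(u')$, which is at least $-m$. This contradiction shows that $m=0$.

Thus every $\nu_L$ is invariant under translation by $\ker(1+\eta)\subset G_2$. Apply (5.3) with $L'=(1+\eta)^{-1}L$. It shows that the oscillation (maximum minus minimum) of $\nu_{L'}$ is at least $\mathrm N(1+\eta)$ times that of $\nu_L$. Taking $L$ of maximal oscillation and using (5.1), we conclude that every $\nu_L$ vanishes. ∎

Call a function $\xi:G\to\mathbb C^\times$ *rigid* if $v(\xi)$ is constant and $\xi(x+t)/\xi(x)$ reduces to $1$ for all $x\in G$ and $t\in A$. Rigid functions form a group. It contains the constants and the characters, since $p$-th roots of unity reduce to $1$.

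**Proposition 5.4.** Let $\mathfrak a\nmid 6$ have prime norm $N$. Every $\eta$-multiplier with divisor $D_{\mathfrak a}$ is rigid on $G$.

*Proof.* First let $u\in G$, and let $\psi$ be a multiplier with divisor $\Delta_u=[u]+[-u]-2[0]$. By Proposition 5.3, we can scale $\psi$ so that $v(\psi^{(2)})=0$ on $G_2$. By Lemma 5.2, both $\bar\psi$ and $1/\bar\psi$ have half degree.

On a coset of $A$, the product of these two polynomials has degree at most $p-1$ and takes the value $1$ at $p$ points. So both polynomials are constant, and $\psi$ is rigid.

Now let $\xi$ have divisor $D_{\mathfrak a}$, and let $\pi:K/L\to K/\mathfrak a^{-1}L$ be the projection. For $u\in G$, the multiplier

$$\xi_u(x)=\frac{\xi(x+u)\,\xi(x-u)}{\xi(x)^2}$$

has divisor $\Delta_{\pi u}\circ\pi-N\Delta_u$. By Lemma 2.2, its restriction to $G$ is $c\chi\cdot(\psi'\circ\pi)\,\psi^{-N}$, where $\psi'$ and $\psi$ have divisors $\Delta_{\pi u}$ and $\Delta_u$. So $\xi_u$ is rigid.

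Thus $v(\xi)$ has constant second differences in each direction on a finite group. It is therefore constant, and we scale $\xi$ so that $v(\xi)=0$.

Let $t$ generate $A$. On each coset of $A$, the function $\bar\xi_t$ is constant and has product $1$. The residue field has no nontrivial $p$-th root of unity, so $\bar\xi_t=1$. Hence $\bar\xi(x+t)/\bar\xi(x)$ is constant on each coset. It too has product $1$, and so equals $1$. ∎

## 6. Proof of Theorem A

Fix $\mathfrak f\ne\mathcal O$ and an ideal $\mathfrak a\nmid6\mathfrak f$ of prime norm. Write $\varepsilon=\varepsilon_{\mathfrak f}$ and $\mathbf u=\mathbf u_{\mathfrak a}$. Let $x\in K/L$ have annihilator $\mathfrak f$.

**Proposition 6.1** (Frobenius congruence). Let $p\ge11$ be a prime not dividing $\mathrm N(\mathfrak{af})\,[\mathcal O:\mathbb Z[\varepsilon]]$. Suppose $p\mathcal O=\mathfrak{pq}$, with primes $\mathfrak p$ and $\mathfrak q$ of degrees $1$ and $2$. For every valuation $v$ on $\mathbb C$ extending the $\mathfrak p$-adic valuation,

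$$v(\mathbf u(x,L))=0,\qquad v\big(\mathbf u(x,\mathfrak p^{-1}L)-\mathbf u(x,L)^p\big)>0.$$

*Proof.* Let $n\mid p-1$ be the order of $\varepsilon$ modulo $\mathfrak p$, and put $\eta=\varepsilon^n$. The image of $\varepsilon$ generates the field $\mathcal O/\mathfrak q=\mathbb F_{p^2}$, so $\eta\not\equiv1\pmod{\mathfrak q}$. Thus $(*)$ holds.

Let $\psi$ be a normalized $\varepsilon$-multiplier with divisor $D_{\mathfrak a}$. By Proposition 5.4, $\psi^{(n)}$ is rigid on the fixed group of $\eta$. Its values at $\pm x$ are $\mathbf u(x,L)^{\pm n}$. They have the same valuation, so $v(\mathbf u(x,L))=0$.

The push-forward of $\psi$ to $K/\mathfrak p^{-1}L$ is normalized and has divisor $D_{\mathfrak a}$. The set $A\setminus\{0\}$ consists of $(p-1)/n$ orbits of $\varepsilon$, each of length $n$. Hence

$$\mathbf u(x,\mathfrak p^{-1}L)=\prod_{t\in A}\psi(x+t)=\psi(x)\prod_{t\in(A\setminus0)/\langle\varepsilon\rangle}\psi^{(n)}(x+t).$$

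By rigidity, each factor in the last product is congruent to $\psi(x)^n$. ∎

### Algebraicity

Primes $p$ as in Proposition 6.1 exist by Chebotarev's theorem. If $\mathbf u(x,L)$ were transcendental, the $\mathfrak p$-adic valuation would extend to $K(\mathbf u(x,L))$, and then to $\mathbb C$, with $v(\mathbf u(x,L))=1$. This contradicts the proposition. So all the values are algebraic.

### Reciprocity

The number $\mathbf u[\mathfrak b]=\mathbf u(1,\mathfrak{fb}^{-1})$ depends only on the narrow ray class of $\mathfrak b$. Let $E'/K$ be a finite Galois extension containing these finitely many numbers, the field $K(\mathfrak f)$, and the normal closure $\tilde K$ of $K$.

Let $\sigma\in\mathrm{Gal}(E'/K)$ be nontrivial on $\tilde K$, and write $\sigma|_{K(\mathfrak f)}=\sigma_{\mathfrak c}$. Infinitely many primes $\mathfrak P$ of $E'$ have Frobenius $\sigma$ and lie over a degree one prime $\mathfrak p$ of $K$. Such a $\mathfrak p$ is inert in $\tilde K$, so Proposition 6.1 applies to all but finitely many of them. For these,

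$$\sigma\,\mathbf u[\mathfrak b]\equiv\mathbf u[\mathfrak b]^p\equiv\mathbf u[\mathfrak{pb}]=\mathbf u[\mathfrak{cb}]\pmod{\mathfrak P}.$$

Since this holds for infinitely many $\mathfrak P$, we have $\sigma\,\mathbf u[\mathfrak b]=\mathbf u[\mathfrak{cb}]$.

These elements $\sigma$ form the nontrivial coset of a subgroup of index two, so they generate $\mathrm{Gal}(E'/K)$. The formula therefore holds for every $\sigma$. By (3.3), we conclude that

$$\mathbf u(x,L)\in K(\mathfrak f),\qquad\sigma_{\mathfrak c}\,\mathbf u(x,L)=\mathbf u(x,\mathfrak c^{-1}L)\tag{6.1}$$

for all integral $\mathfrak c$ prime to $\mathfrak f$.

### The real place

Complex conjugation above the real place is $\tau=\sigma_{(\alpha)}$, where $\alpha\in1+\mathfrak f$ is negative. By (6.1) and (3.3),

$$\tau\,\mathbf u(x,L)=\mathbf u(-\alpha x,L)=\mathbf u(x,L)^{-1}.\tag{6.2}$$

So the absolute value is $1$ at every place above the real place.

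### Units

We use a norm argument familiar from the theory of Euler systems.

Let $\mathfrak l\nmid\mathfrak{af}$ be a prime. The fibre of $K/\mathfrak lL\to K/L$ over $x$ contains one point $x_0$ with annihilator $\mathfrak f$. Its other points have annihilator $\mathfrak{fl}$. If $x_1$ is one of them, they are the points $\beta x_1$, where $\beta$ runs through positive representatives in $1+\mathfrak f$ of $(\mathcal O/\mathfrak l)^\times$.

By (6.1) at level $\mathfrak{fl}$, we have $\mathbf u(\beta x_1,\mathfrak lL)=\sigma_{(\beta)}\mathbf u(x_1,\mathfrak lL)$. Moreover $\mathrm{Gal}(K(\mathfrak{fl})/K(\mathfrak f))=(\mathcal O/\mathfrak l)^\times/\langle\varepsilon\rangle$. Push forward a normalized $\varepsilon$-multiplier and group the fibre into $\varepsilon$-orbits, as in Proposition 6.1. This gives

$$\mathbf u(x,L)=\mathbf u(x_0,\mathfrak lL)\cdot\mathrm N_{K(\mathfrak{fl})/K(\mathfrak f)}\,\mathbf u(x_1,\mathfrak lL).$$

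Here $\mathbf u(x_0,\mathfrak lL)=\sigma_{\mathfrak l}^{-1}\mathbf u(x,L)$. So by (6.2), $\mathbf u(x,L)^2$ is a norm from $K(\mathfrak{fl})$ whenever $\sigma_{\mathfrak l}=\tau$.

Now let $\mathfrak q$ be any prime of $K$, and let $\alpha$ generate a positive power of $\mathfrak q$. Let $\varepsilon_0$ be a fundamental unit, and let $\ell$ be a sufficiently large rational prime. By Kummer theory, the field $K(\mu_\ell,\varepsilon_0^{1/\ell},\alpha^{1/\ell})$ has degree $\ell^2$ over $K(\mu_\ell)$.

Its intersection with $K(\mathfrak f)$ is Galois of degree prime to $\ell$ over $K$, so it lies in $K(\mu_\ell)$. Being unramified above $\ell$, the intersection is $K$. Chebotarev's theorem therefore gives a prime $\mathfrak l\nmid\mathfrak{afq}$ such that:

- $\sigma_{\mathfrak l}=\tau$ on $K(\mathfrak f)$, and $\mathrm N\mathfrak l\equiv1\pmod\ell$;
- $\varepsilon_0$ is an $\ell$-th power modulo $\mathfrak l$, and $\alpha$ is not.

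The ray class of $\mathfrak q$ modulo $\mathfrak l$ then has order divisible by $\ell$. Since $\ell\nmid[K(\mathfrak f):K]$, every prime $\mathfrak Q\mid\mathfrak q$ of $K(\mathfrak f)$ has residue degree divisible by $\ell$ in $K(\mathfrak{fl})/K(\mathfrak f)$. Hence $\ell$ divides $2\operatorname{ord}_{\mathfrak Q}\mathbf u(x,L)$. As $\ell$ is arbitrarily large, this order is zero.

So $\mathbf u(x,L)$ is a unit. In view of (3.4), Theorem A is proved. ∎

## 7. Proofs of Theorems B and C

### Theorem B

If the real place splits in $E$, every $L_S(s,\chi)$ vanishes to order at least two at $s=0$, and $U=1$ works.

Otherwise $E$ lies in a totally complex $K(\mathfrak f)$, where the primes dividing $\mathfrak f$ are exactly the finite places of $S$. For fixed $S$, Stark's conjecture for an abelian extension implies it for every subextension [T, IV.3.5]. So we may assume $E=K(\mathfrak f)$.

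Let $\mathcal P$ be the set of degree one primes not dividing $6e\,\mathrm N\mathfrak f$. For $\mathfrak a\in\mathcal P$, put $U_{\mathfrak a}=\mathbf\Gamma_{\mathfrak a}(\mathfrak f)$. We claim that for $\mathfrak a,\mathfrak c\in\mathcal P$,

$$U_{\mathfrak a}^{\sigma_{\mathfrak c}-\mathrm N\mathfrak c}=U_{\mathfrak c}^{\sigma_{\mathfrak a}-\mathrm N\mathfrak a}.\tag{7.1}$$

Put $L=\mathfrak f$. Let $\psi$ and $\psi'$ be normalized multipliers with divisor $D_{\mathfrak a}$ for the lattices $L$ and $\mathfrak c^{-1}L$, and let $\pi$ be the projection between the two quotients. Then $(\psi'\circ\pi)/\psi^{\mathrm N\mathfrak c}$ is normalized, with divisor

$$\mathbf 1_{(\mathfrak{ac})^{-1}L}-\mathrm N\mathfrak a\,\mathbf 1_{\mathfrak c^{-1}L}-\mathrm N\mathfrak c\,\mathbf 1_{\mathfrak a^{-1}L}+\mathrm N(\mathfrak{ac})\,\mathbf 1_L.$$

This divisor is symmetric in $\mathfrak a$ and $\mathfrak c$. Evaluating at $1$ and using Lemma 3.1, (3.4) and (6.1) gives (7.1).

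Consider the primes $\mathfrak a\in\mathcal P$ that split completely in $E$. By Chebotarev's theorem, the greatest common divisor of the numbers $\mathrm N\mathfrak a-1$ is $e$. Choose such primes $\mathfrak a_i$ and integers $n_i$ with $\sum n_i(\mathrm N\mathfrak a_i-1)=e$, and put

$$U=\prod_iU_{\mathfrak a_i}^{n_i}.$$

By Theorem A, $U$ is a unit satisfying assertion 2. By reciprocity and (1.2),

$$\log|\sigma U|^2=\sum_in_i(1-\mathrm N\mathfrak a_i)\,\zeta_S'(\sigma,0)=-e\,\zeta_S'(\sigma,0).$$

This is assertion 1.

By (7.1), $U^{\sigma_{\mathfrak c}-\mathrm N\mathfrak c}=U_{\mathfrak c}^{-e}$ for every $\mathfrak c\in\mathcal P$. Let $\lambda^e=U$. Given $g\in\mathrm{Gal}(\overline{\mathbb Q}/K)$, choose $\mathfrak c\in\mathcal P$ with $g|_E=\sigma_{\mathfrak c}$. Then

$$\lambda^{g-\mathrm N\mathfrak c}=\zeta\,U_{\mathfrak c}^{-1},\qquad\zeta^e=1.$$

So $E(\lambda)/K$ is Galois.

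Let $(g',\mathfrak c')$ be a second such pair, and apply $g'-\mathrm N\mathfrak c'$ to this equation. This operator kills $\zeta$. By (7.1), the result is symmetric in the two pairs. Hence $gg'\lambda=g'g\lambda$, which proves assertion 3. ∎

### Theorem C

By Theorem A, the values lie in $K^{\rm ab}$. Suppose $g\in\mathrm{Gal}(K^{\rm ab}/K)$ fixes all of them.

Let $\chi$ be a finite order character ramified at the real place, with finite conductor $\mathfrak f$. Then $K(\mathfrak f)$ is totally complex, and $L(s,\chi)$ has a simple zero at $s=0$. By (1.2) and reciprocity,

$$\sum_{\sigma\in\mathrm{Gal}(K(\mathfrak f)/K)}\chi(\sigma)\log|\sigma\,\mathbf\Gamma_{\mathfrak a}(\mathfrak f)|^2=\big(\bar\chi(\mathfrak a)-\mathrm N\mathfrak a\big)L'(0,\chi)\ne0.$$

Replacing $\sigma$ by $\sigma g$ multiplies the left side by $\chi(g)$, so $\chi(g)=1$.

Such characters exist; the character of $K(i)/K$ is one. They form the nontrivial coset of a subgroup of index two, so they generate the character group of $\mathrm{Gal}(K^{\rm ab}/K)$. Hence $g=1$. ∎
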